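\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}}
\newcommand{\Qed}{\hfill\qedsymbol\medskip}

\begin{document}

\title{Symplectic homology and a smooth closing lemma for contactomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use symplectic homology to create periodic points of contactomorphisms with slowly growing conformal factor by $C^\infty$-small perturbations, in all dimensions. We deduce that conservative contactomorphisms are nowhere dense in the identity component of the contactomorphism group of the standard sphere, and that Lyapunov stability of a time-periodic homogeneous Hamiltonian system is never robust.
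\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Closing orbits of contactomorphisms}

Let $(M^{2n-1},\xi=\ker\alpha)$ be a closed contact manifold with Reeb flow $R_t$. Let $\Cont_0(M)$ be the group of contactomorphisms which are contact isotopic to the identity, with the $C^\infty$-topology. The {\it conformal factor} $\kappa_\phi>0$ of $\phi\in\Cont_0(M)$ is defined by $\phi^*\alpha=\kappa_\phi\alpha$. Put
\[
\Gamma_k(\phi):=\max_M\,\max\big(\kappa_{\phi^k},\,1/\kappa_{\phi^k}\big),\qquad k\geq 0.
\]
We call $\phi$ {\it conservative} if this sequence is bounded, and {\it slow} if
\begin{equation}\label{eq-slow}
\sum_{k\geq0}\frac1{\Gamma_k(\phi)}=+\infty .
\end{equation}
Neither property depends on $\alpha$. The Jacobian of $\phi$ is $\kappa_\phi^n$, so a contactomorphism which preserves some contact form, or some continuous volume form, is conservative. We study two questions.

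\begin{itemize}
\item[(Q1)] Can one create a periodic point of $\phi$ by a $C^\infty$-small perturbation?
\item[(Q2)] Can conservative maps be dense in a non-empty open subset of $\Cont_0(M)$?
\end{itemize}

The first is the contact case of the smooth closing problem \cite{Sm,He98}, in its weak form, where the position of the periodic point is not prescribed. The second is tied to it, since a periodic point at which the conformal factor differs from $1$ is the basic robust obstruction to being conservative. On the circle, rotation numbers answer both questions: yes and no, respectively. To our knowledge, in higher dimensions neither was answered for any contact sphere.

We answer (Q2) in the negative for the standard spheres of all dimensions and for their space forms. We do the same for positive contactomorphisms of a large class of manifolds, which includes most cosphere bundles. The tool is a positive answer to (Q1) for slow maps. For maps which are not slow we leave (Q1) open.

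\subsection{The manifolds and the maps}

For a Liouville domain $W$, let $SH(W)$ be its symplectic homology over $\Z_2$, taken over all free homotopy classes of loops \cite{Vi}.

\begin{defin}\label{def-good}
A closed contact manifold is {\it good} if one of its finite covers is the contact boundary of a Liouville domain $W$ such that
\[
\dim SH(W)=\infty,\qquad\text{or}\qquad SH(W)=0\ \text{ and }\ \chi(W)\neq0 .
\]
\end{defin}

\begin{exam}\label{ex-good}
(a) The ball has $SH=0$ and $\chi=1$. So the standard sphere $S^{2n-1}$ is good, and so is its quotient by any finite subgroup of $U(n)$ acting freely.

(b) Let $Q$ be a closed connected manifold whose free loop space $LQ$ satisfies
\begin{equation}\label{eq-loops}
\dim H_*(LQ;\Z_2)=\infty .
\end{equation}
Since $SH(D^*Q)\cong H_*(LQ;\Z_2)$ \cite{Vi,AS}, the cosphere bundle $S^*Q$ is good. Condition \eqref{eq-loops} holds if $\pi_1(Q)$ has infinitely many conjugacy classes. It also holds if $Q$ is simply connected and not a point \cite{VS}.
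\end{exam}

The {\it Hamiltonian} $h_s$ of a smooth path $\{\phi_s\}$ of contactomorphisms is given by $h_s(\phi_sx)=\alpha(\partial_s\phi_sx)$. Following \cite{ElP}, the path is {\it positive} if $h>0$ and {\it non-negative} if $h\geq0$. We write $\Cont_+(M)$ for the set of endpoints of positive paths issuing from the identity, and call its elements {\it positive}.

Suppose that $R_T=\id$ for some $T>0$. Then for any path $\{\phi_t\}_{t\in[0,1]}$ the path $\{R_{NTt}\phi_t\}$ is positive once the integer $N$ is large. Hence
\[
\Cont_+(M)=\Cont_0(M)\quad\text{whenever $M$ has a periodic Reeb flow.}
\]
This covers Example~\ref{ex-good}(a) and the cosphere bundles of the compact rank one symmetric spaces.

\subsection{The closing lemma and its consequences}

\begin{thm}\label{thm-closing}
Let $M$ be good and let $\phi\in\Cont_+(M)$ be slow. Let $\{\phi_s\}_{s\in[-1,1]}$ be a non-negative path with $\phi_0=\phi$ and with Hamiltonian $h_s$. Assume that every orbit of $\phi$ meets the set $\{h_0>0\}$.

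Then for every $\epsilon>0$ there is $s\in[-\epsilon,\epsilon]$ such that $\phi_s$ has a periodic point.
\end{thm}

For instance, one may take $\phi_s=R_s\phi$. The perturbation can also be localized.

\begin{cor}\label{cor-local}
Let $M$ and $\phi$ be as above, and let $U\subset M$ be an open set meeting every orbit of $\phi$. Then there are contactomorphisms $\chi$, supported in $U$ and arbitrarily $C^\infty$-close to the identity, such that $\chi\phi$ has a periodic point in $U$.
\end{cor}

Both statements are proved in Section~\ref{sec-closing}. Here is the answer to (Q2).

\begin{thm}\label{thm-nowhere}
Let $M$ be good. Every slow element of $\Cont_+(M)$ is a $C^\infty$-limit of positive contactomorphisms having a hyperbolic periodic point. The slow maps, and in particular the conservative ones, are nowhere dense in $\Cont_+(M)$.

Thus $\Cont_0(S^{2n-1})$ has an open and dense subset on which $\sum_k1/\Gamma_k<\infty$, and no element of this subset preserves a continuous volume form.
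\end{thm}

The proof is in Section~\ref{sec-appl}. Condition \eqref{eq-slow} allows $\Gamma_k$ to grow linearly. The next result, proved in Section~\ref{sec-S3}, shows that no higher power can be allowed in Theorem~\ref{thm-closing}.

\begin{prop}\label{prop-sharp}
For every $\delta>0$ there is $\phi\in\Cont_0(S^3)$ with $\Gamma_k(\phi)=O(k^{1+\delta})$ such that $R_s\phi$ has no periodic points for all sufficiently small $|s|$.
\end{prop}

\begin{rem}\label{rem-history}
The $C^1$ closing lemma is due to Pugh \cite{Pu}. In the $C^\infty$-topology, closing lemmas are known for three-dimensional Reeb flows \cite{Ir} and for area-preserving surface maps \cite{AI,CGPZ,EH}. In higher dimensions they are known for special systems, such as the Reeb flows of ellipsoids and related flows \cite{CDPT}, certain pseudo-rotations \cite{CS}, and partially hyperbolic maps with one-dimensional center \cite{GS}. For Hamiltonian flows they can fail \cite{He91}. Those theorems prescribe the position of the periodic orbit, which Theorem~\ref{thm-closing} does not. In exchange, it restricts neither the dimension nor the dynamics along $\xi$.

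Generic contact dynamics near hyperbolic behavior is studied in \cite{Ch,GH}. In particular, Chaidez \cite{Ch} constructs robustly mixing contactomorphisms. So topological mixing can be robust, in contrast with Theorem~\ref{thm-nowhere}.
\end{rem}

\begin{rem}
Applied to $\phi_s=R_{1+s}$, Theorem~\ref{thm-closing} gives a closed Reeb orbit. Dropping the assumption that $M$ is good would therefore prove the Weinstein conjecture.
\end{rem}

\subsection{Applications: instability of homogeneous Hamiltonians}

Consider Hamiltonians $H(t,z)$, smooth and $1$-periodic in $t$, of one of two kinds.
\begin{itemize}
\item[(A)] $z\in\R^{2n}\setminus\{0\}$ and $H(t,az)=a^2H(t,z)$ for $a>0$. Put $r(z):=|z|^2$.
\item[(B)] $z=(q,p)\in T^*Q\setminus Q$, where $Q$ satisfies \eqref{eq-loops}, $H>0$, and $H(t,q,ap)=aH(t,q,p)$ for $a>0$. Put $r(z):=|p|$, for a fixed metric on $Q$.
\end{itemize}
Each class carries the $C^\infty$-topology of the restrictions to $\{r=1\}$. We call $H$ {\it stable} if there is $C$ such that
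\begin{equation}\label{eq-stable}
r(z(t))\leq C\,r(z(0))\quad\text{for every solution $z$ and all }t\geq0 .
\end{equation}
In case (A) this is Lyapunov stability of the origin.

\begin{thm}\label{thm-ham}
In each of the classes (A) and (B), the stable Hamiltonians are nowhere dense.
\end{thm}

\begin{rem}
Linear systems behave differently. By the strong stability theory of Krein and Gelfand--Lidskii \cite{GL}, the stable periodic {\it quadratic} Hamiltonians have non-empty interior among all periodic quadratic Hamiltonians. By Theorem~\ref{thm-ham}, strong stability disappears once non-linear homogeneous perturbations are allowed.
\end{rem}

Let $g_t$ be a $1$-periodic family of Riemannian metrics on $Q$. The Hamiltonian $|p|_{g_t}$ describes the light rays of the Lorentzian metric $-dt^2+g_t$. Its stability means that there is a uniform bound on the factor by which the frequency of a ray can increase.

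\begin{thm}\label{thm-light}
Let $Q$ satisfy \eqref{eq-loops}. For a $C^\infty$-residual set of $1$-periodic families of metrics $g_t$ on $Q$, the Hamiltonian $|p|_{g_t}$ is not stable.
\end{thm}

Theorems~\ref{thm-ham} and \ref{thm-light} are proved in Section~\ref{sec-appl}.

\subsection{Scheme of the proof}

On the circle one closes orbits by showing that a small positive shift increases the rotation number. On real projective spaces one can imitate this with Givental's non-linear Maslov index \cite{Gi}. Spheres of dimension at least three have no such monotone invariant, because they carry contractible positive loops \cite{EKP}. They even have contactomorphisms without translated points \cite{Ca}. We therefore work with Floer groups and the maps between them, and extract no numerical invariant.

Suppose that no $\phi_s$ with $|s|\leq\epsilon$ has a periodic point. Then each iterate $\phi_s^k$ has a Floer homology, which does not change with $s$. Since $\phi$ is positive, the groups of the maps $\phi^k$ form a persistence module indexed by $k$, whose limit is $SH(W)$.

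The path $s\mapsto\phi^{-k}\phi_s^k$ is a product of $k$ conjugates of one small positive path. By \eqref{eq-slow}, for large $k$ these add up to more than one further application of $\phi$. It follows that the maps of the persistence module are eventually isomorphisms. So $SH(W)$ is the Floer homology of a single iterate. That group is finite-dimensional, and its Euler characteristic is $\chi(W)$ because the iterate has no fixed points. This contradicts Definition~\ref{def-good}.

Closing by monotone families, with Floer theory as the obstruction, goes back to Irie \cite{Ir}. The Floer groups are those of Merry and Uljarevi\'c \cite{MU}, and their invariance is due to Uljarevi\'c and Zhang \cite{UZ}. Continuation maps along non-negative paths were used to study positive loops in \cite{UZ,CHK}.

\subsection{Plan of the paper}

Section~\ref{sec-paths} contains the algebra of non-negative paths, and Section~\ref{sec-floer} the Floer theory. They are combined in Section~\ref{sec-closing} to prove the closing lemma. Section~\ref{sec-appl} derives the dynamical consequences, and Section~\ref{sec-S3} constructs the example on $S^3$.

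\section{Conformal factors and non-negative paths}\label{sec-paths}

\subsection{Growth sequences}

The identity $\kappa_{\phi^{a+b}}=(\kappa_{\phi^b}\circ\phi^a)\,\kappa_{\phi^a}$ gives
\begin{equation}\label{eq-growth}
\Gamma_{jL+i}(\phi)\geq\Gamma_{jL}(\phi)/\Gamma_i(\phi),\qquad 0\leq i<L .
\end{equation}

\begin{lemma}\label{lem-growth}
(i) If $\phi$ is slow, then so is $\phi^L$ for every $L\geq1$.

(ii) If $\phi^L(x)=x$ and $\kappa_{\phi^L}(x)\neq1$, then $\Gamma_k(\phi)$ grows exponentially. This applies, in particular, to every hyperbolic periodic point $x$.
\end{lemma}

\pf{Lemma~\ref{lem-growth}}
By \eqref{eq-growth}, $\sum_k1/\Gamma_k\leq\big(\sum_{i<L}\Gamma_i\big)\sum_j1/\Gamma_{jL}$, which gives (i). In (ii) we have $\kappa_{\phi^{jL}}(x)=\kappa_{\phi^L}(x)^j$, and \eqref{eq-growth} handles the remaining iterates. Finally, $\kappa_{\phi^L}(x)$ is the eigenvalue of $D_x\phi^L$ on $T_xM/\xi_x$, so it differs from $1$ at a hyperbolic point.
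\Qed

\subsection{Products of paths}

Let $\cG$ be the group of smooth paths $A:[0,1]\to\Cont_0(M)$ with $A(0)=\id$, under {\it pointwise} multiplication. Write $h^A$ for the Hamiltonian of $A$. For a contactomorphism $\psi$ and a function $h$ put $\psi_*h:=(\kappa_\psi h)\circ\psi^{-1}$. The chain rule gives
\begin{equation}\label{eq-product}
h^{AB}_t=h^A_t+A(t)_*h^B_t,\qquad h^{\psi A\psi^{-1}}_t=\psi_*h^A_t .
\end{equation}
The first formula also holds for paths which do not start at the identity.

By \eqref{eq-product}, the set $\cN\subset\cG$ of non-negative paths is closed under products and under conjugation by a fixed contactomorphism. Write $A\leq B$ if $h^A\leq h^B$ pointwise. Then
\begin{equation}\label{eq-order}
A\leq B\iff A^{-1}B\in\cN .
\end{equation}
Let $R^c\in\cG$ be the path $t\mapsto R_{ct}$. Its Hamiltonian is the constant $c$.

For $A,B\in\cN$ write $A\sim B$ if they are joined by a $C^\infty$-continuous family of elements of $\cN$ with a common endpoint. This relation is compatible with products. Also, $A\sim A\circ u$ for every smooth non-decreasing surjection $u:[0,1]\to[0,1]$, by linear interpolation between $u$ and the identity.

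\begin{lemma}\label{lem-commute}
Let $A,B\in\cN$ have endpoints $a,b$. Then
\[
AB\sim B\,(b^{-1}Ab)\qquad\text{and}\qquad AB\sim(aBa^{-1})\,A .
\]
\end{lemma}

\pf{Lemma~\ref{lem-commute}}
Choose reparametrizations $u,v$ with $u=0$ on $[0,\frac12]$ and $v=1$ on $[\frac12,1]$. The paths $(A\circ u)(B\circ v)$ and $(B\circ v)\,b^{-1}(A\circ u)b$ coincide: both equal $B\circ v$ on $[0,\frac12]$ and $(A\circ u)b$ on $[\frac12,1]$. This proves the first relation. Applying it to the pair $aBa^{-1},A$ gives the second.
\Qed

\begin{prop}\label{prop-collect}
Let $A_1,\dots,A_k\in\cN$ satisfy $h^{A_j}\geq c_j\geq0$, and put $c:=\sum_jc_j$.

(i) There is $N\in\cN$ with $A_1\cdots A_k\sim R^cN$.

(ii) If $P\in\cN$ and $h^P\leq c$, then there are $N',N''\in\cN$ with
\[
A_1\cdots A_k\sim PN'\sim N''P .
\]
\end{prop}

\pf{Proposition~\ref{prop-collect}}
By \eqref{eq-order}, $A_j=R^{c_j}N_j$ with $N_j\in\cN$. The first relation of Lemma~\ref{lem-commute} moves a Reeb factor to the left past an element of $\cN$, and replaces that element by a conjugate, which is again in $\cN$. Moving all the Reeb factors to the left gives (i).

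In (ii), \eqref{eq-order} gives $P^{-1}R^c\in\cN$, so we may take $N':=(P^{-1}R^c)N$. The second relation of Lemma~\ref{lem-commute} then provides $N''$.
\Qed

\section{Floer homology of contact isotopies}\label{sec-floer}

\subsection{The Floer groups}

Let $W$ be a Liouville domain with contact boundary $(M,\alpha)$. Let $\widehat W$ be its completion, whose end is $M\times[1,\infty)$ with Liouville form $r\alpha$. We fix signs so that $rh_t$ generates the lift of the contact flow of $h_t$. The lift of a contactomorphism $\psi$ is
\begin{equation}\label{eq-lift}
(x,r)\mapsto\big(\psi(x),\,r/\kappa_\psi(x)\big).
\end{equation}

A contact Hamiltonian $h\in C^\infty(\R/\Z\times M)$ is {\it admissible} if its time-one map has no fixed points. This is an open condition. We use the following results.

\begin{itemize}
\item[(F1)] (\cite{MU}, see also \cite{UZ}.) Let $h$ be admissible. Any non-degenerate Hamiltonian on $\widehat W$ which equals $rh$ for large $r$ has a Floer homology over $\Z_2$. It is finite-dimensional and, up to canonical isomorphism, depends only on $h$. It is denoted by $HF(h)$.
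\item[(F2)] (\cite{MU}.) For admissible $h\leq g$ there is a continuation map $HF(h)\to HF(g)$. These maps are compatible with composition, and the map is the identity for $h=g$. The direct limit over the admissible constants $h\equiv T$ is $SH(W)$.
\item[(F3)] (\cite{UZ}.) If $h^\sigma$, $\sigma\in[0,1]$, is a smooth family of admissible Hamiltonians with $\partial_\sigma h^\sigma\geq0$, then $HF(h^0)\to HF(h^1)$ is an isomorphism.
\end{itemize}

Almost every constant is admissible, since the periods of closed Reeb orbits form a null set. We apply (F3) only to families obtained by adding constants to a given Hamiltonian.

\begin{lemma}\label{lem-pairs}
Let $h^\tau\leq g^\tau$, $\tau\in[0,1]$, be $C^\infty$-continuous families of admissible Hamiltonians, not necessarily monotone in $\tau$. Then the continuation maps $HF(h^\tau)\to HF(g^\tau)$ for different $\tau$ agree up to isomorphisms of their sources and targets.
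\end{lemma}

\pf{Lemma~\ref{lem-pairs}}
By compactness there is $\delta>0$ such that $h^\tau+\sigma$ and $g^\tau+\sigma$ are admissible for all $\tau$ and all $|\sigma|\leq3\delta$. Let $\tau,\tau'$ be so close that $|h^\tau-h^{\tau'}|\leq\delta$ and $|g^\tau-g^{\tau'}|\leq\delta$. The inequalities
\[
h^\tau\leq h^{\tau'}+\delta\leq h^\tau+2\delta\leq h^{\tau'}+3\delta
\]
give three continuation maps. By (F3), both compositions of two consecutive ones are isomorphisms. Hence all three are isomorphisms. The same holds for $g$. Together with (F3), this shows that the horizontal arrows of the commutative diagram
\[
\begin{array}{ccccc}
HF(h^\tau)&\longrightarrow&HF(h^{\tau'}+\delta)&\longleftarrow&HF(h^{\tau'})\\
\downarrow&&\downarrow&&\downarrow\\
HF(g^\tau)&\longrightarrow&HF(g^{\tau'}+\delta)&\longleftarrow&HF(g^{\tau'})
\end{array}
\]
are isomorphisms. It remains to subdivide $[0,1]$.
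\Qed

In the next lemma it matters that admissibility excludes {\it all} fixed points, whatever their conformal factor.

\begin{lemma}\label{lem-euler}
If $\chi(W)\neq0$, then $HF(h)\neq0$ for every admissible $h$.
\end{lemma}

\pf{Lemma~\ref{lem-euler}}
Let $\psi$ be the time-one map of $h$, and let $\Psi_t$ be the flow of a Hamiltonian as in (F1). Choose $r_0$ so large that $\Psi_1$ is given by \eqref{eq-lift} on $\{r\geq r_0\}$. Then $\Psi_1$ has no fixed points there. Let $W_0:=\widehat W\setminus\{r>r_0\}$, and let $\pi:\widehat W\to W_0$ be the retraction along the rays $\{x\}\times[r_0,\infty)$.

The map $\pi\Psi_1:W_0\to W_0$ is homotopic to the identity through the maps $\pi\Psi_t$. It has no fixed point $(x,r_0)$ on the boundary, because this would force $\psi(x)=x$. So its fixed points are those of $\Psi_1$, and the two maps agree near them. By the Lefschetz theorem, the indices of these fixed points add up to $\chi(W)$.

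The fixed points generate the Floer complex. Their indices $\pm1$ record the parity of the Conley--Zehnder index, which the differential reverses. The complex thus has non-zero Euler characteristic, and cannot be acyclic.
\Qed

\subsection{From Hamiltonians to paths}

Fix a smooth non-decreasing function $\beta:[0,1]\to[0,1]$ which equals $0$ near $0$ and $1$ near $1$. Call $A\in\cG$ {\it admissible} if $A(1)$ has no fixed points, and in that case put
\[
HF(A):=HF\big(\beta'(t)\,h^A_{\beta(t)}\big).
\]
The Hamiltonian on the right is $1$-periodic and has time-one map $A(1)$. It depends on $A$ continuously and monotonically. So there are continuation maps $HF(A)\to HF(B)$ for admissible $A\leq B$, and Lemmas~\ref{lem-pairs} and \ref{lem-euler} hold for paths. Let $HF_\infty$ be the direct limit over all admissible paths.

\begin{lemma}\label{lem-limit}
$\dim HF_\infty=\dim SH(W)$.
\end{lemma}

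\pf{Lemma~\ref{lem-limit}}
The admissible paths $R^T$ are cofinal, and $HF(R^T)=HF(T\beta')$. All the Hamiltonians $T\big((1-\tau)\beta'+\tau\big)$, $\tau\in[0,1]$, have time-one map $R_T$. By Lemma~\ref{lem-pairs}, for admissible $T\leq T'$ the maps $HF(R^T)\to HF(R^{T'})$ and $HF(T)\to HF(T')$ have the same rank $\rho(T,T')$. All these spaces are finite-dimensional, so both direct limits have dimension $\sup_T\lim_{T'\to\infty}\rho(T,T')$.
\Qed

\section{Periodic points in monotone families}\label{sec-closing}

The following proposition holds for every Liouville domain.

\begin{prop}\label{prop-main}
Let $M=\partial W$. Let $P\in\cG$ be a positive path whose endpoint $\phi$ is slow. Let $\{\phi_s\}_{|s|\leq\epsilon}$ be a positive path with $\phi_0=\phi$, and assume that no $\phi_s$ has a periodic point.

Then $HF(P^k)\to HF_\infty$ is an isomorphism for all large $k$.
\end{prop}

\pf{Proposition~\ref{prop-main}}
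Every path ending at some $\phi_s^k$, with $k\geq1$ and $|s|\leq\epsilon$, is admissible. In particular, the paths $P\leq P^2\leq\cdots$ are admissible.

\medskip\noindent
{\sc Step 1: accumulating the perturbation.}
The paths
\[
E_+(t):=\phi^{-1}\phi_{\epsilon t},\qquad E_-(t):=\phi_{-\epsilon t}^{-1}\,\phi
\]
belong to $\cG$ and are positive. Indeed, $E_-$ is the inverse of a path with negative Hamiltonian. Let $c>0$ be a lower bound for both Hamiltonians. Put
\[
U_k(t):=\phi^{-k}\phi_{\epsilon t}^k,\qquad V_k(t):=\phi_{-\epsilon t}^{-k}\,\phi^k,\qquad E_\pm^{(j)}:=\phi^{-j}E_\pm\phi^j .
\]
Substituting $\phi_{\epsilon t}=\phi E_+(t)$ and $\phi_{-\epsilon t}^{-1}=E_-(t)\phi^{-1}$, we get
\[
U_k=E_+^{(k-1)}\cdots E_+^{(1)}E_+^{(0)},\qquad V_k=E_-^{(0)}E_-^{(1)}\cdots E_-^{(k-1)} .
\]
Only the unperturbed map $\phi$ appears in the conjugations. Since $\kappa_{\phi^{-j}}=1/(\kappa_{\phi^j}\circ\phi^{-j})$, formula \eqref{eq-product} bounds the Hamiltonians of $E^{(j)}_\pm$ from below by $c/\Gamma_j(\phi)$. By \eqref{eq-slow} there is $k_0\geq1$ with
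\[
c\sum_{j<k_0}\frac1{\Gamma_j(\phi)}\geq\max h^P .
\]
Fix $k\geq k_0$. Proposition~\ref{prop-collect}(ii) gives $N,N'\in\cN$ such that
\begin{equation}\label{eq-factor}
U_k\sim PN,\qquad V_{k+1}\sim N'P .
\end{equation}

\medskip\noindent
{\sc Step 2: the map $HF(P^k)\to HF(P^{k+1})$ is injective.}
Consider the family in $\cN$ which first runs through the paths $t\mapsto U_k(\tau t)$, $\tau\in[0,1]$, and then follows the first homotopy in \eqref{eq-factor}. It leads from the constant path to $PN$.

For each member $A$ of this family we have $P^k\leq P^kA$, and $P^kA$ ends at some $\phi_s^k$ with $0\leq s\leq\epsilon$. So Lemma~\ref{lem-pairs} applies. At the start of the family the continuation map is the identity. Hence $HF(P^k)\to HF(P^{k+1}N)$ is an isomorphism. It factors through $HF(P^{k+1})$, which proves injectivity.

\medskip\noindent
{\sc Step 3: the same map is surjective.}
Now run through the paths $t\mapsto V_{k+1}(\tau t)$, and then follow the second homotopy in \eqref{eq-factor}. This family leads from the constant path to $N'P$.

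For each member $A$ we have $P^{k+1}A^{-1}\leq P^{k+1}$ by \eqref{eq-order}, and $P^{k+1}A^{-1}$ ends at some $\phi_s^{k+1}$ with $-\epsilon\leq s\leq0$. By Lemma~\ref{lem-pairs}, the map $HF(P^k(N')^{-1})\to HF(P^{k+1})$ is an isomorphism. Since $P^k(N')^{-1}\leq P^k\leq P^{k+1}$, it factors through $HF(P^k)$. This proves surjectivity.

\medskip\noindent
{\sc Step 4: passing to the limit.}
Steps 2 and 3 apply to every $k\geq k_0$. So $HF(P^k)\to HF(P^kP^K)$ is an isomorphism for every $K\geq1$. Put $b:=\min h^P>0$. By Proposition~\ref{prop-collect}(i), $P^K\sim R^{bK}N_K$ for some $N_K\in\cN$. By Lemma~\ref{lem-pairs}, the map
\[
HF(P^k)\to HF(B_K),\qquad B_K:=P^kR^{bK}N_K,
\]
is an isomorphism too.

By \eqref{eq-product}, $h^{B_K}\geq bK\min_{t}\min_M\kappa_{P(t)^k}$, and the right-hand side tends to infinity with $K$. Thus the paths $B_K$ are cofinal. Every element of $HF_\infty$ comes from some $HF(B_K)$, hence from $HF(P^k)$. An element of $HF(P^k)$ which vanishes in $HF_\infty$ vanishes in some $HF(B_K)$, hence is zero.
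\Qed

\pf{Theorem~\ref{thm-closing}}
The open sets $\phi^j(\{h_0>0\})$, $j\in\Z$, cover $M$. Take a finite subcover and apply a power of $\phi$ to it. We find $L$ such that the sets with $0\leq j<L$ already cover $M$. By \eqref{eq-product}, the Hamiltonian of the path $s\mapsto\phi_s^L$ is $\sum_{j<L}(\phi_s^j)_*h_s$. It is strictly positive at $s=0$, hence for small $|s|$. The map $\phi^L$ is positive, and it is slow by Lemma~\ref{lem-growth}(i). Replacing $\phi_s$ by $\phi^L_s$ and decreasing $\epsilon$, we may assume that $\{\phi_s\}_{|s|\leq\epsilon}$ is positive.

Choose a positive path $P\in\cG$ ending at $\phi$. Lift $P$, and then $\{\phi_s\}$, to the finite cover in Definition~\ref{def-good}. Hamiltonians and conformal factors pull back to the cover, and periodic points of the lifts project to periodic points. So we may assume that $M=\partial W$.

Suppose that no $\phi_s$ with $|s|\leq\epsilon$ has a periodic point. By Proposition~\ref{prop-main} and Lemma~\ref{lem-limit}, $\dim SH(W)=\dim HF(P^k)$ for large $k$. This number is finite by (F1). If $\chi(W)\neq0$, it is non-zero by Lemma~\ref{lem-euler}. Both alternatives of Definition~\ref{def-good} are thus violated.
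\Qed

\pf{Corollary~\ref{cor-local}}
The images under the powers of $\phi$ of the open sets with closure in $U$ cover $M$. By compactness, some open set $U'$ with closure in $U$ meets every orbit. Choose $h\geq0$, supported in $U$ and positive on $U'$, and let $\chi_s$ be its contact flow. By Theorem~\ref{thm-closing}, $\chi_s\phi$ has a periodic orbit for arbitrarily small $|s|$. If this orbit avoided $U$, it would be an orbit of $\phi$ avoiding $U$, and there are none.
\Qed

\section{Applications to dynamics}\label{sec-appl}

\subsection{Hyperbolic periodic points}

\begin{lemma}\label{lem-hyp}
Let $x$ be a periodic point of $\psi\in\Cont_0(M)$. There is an autonomous contact flow $\chi_\tau$ such that $x$ is a hyperbolic periodic point of $\psi\chi_\tau$ for all small $\tau>0$.
\end{lemma}

\pf{Lemma~\ref{lem-hyp}}
Let $L$ be the minimal period of $x$. Take a Darboux chart centered at $x$, with $\xi=\ker(dw-\sum p_i\,dq_i)$, containing no other point of the orbit. Cut off the contact Hamiltonian of the flow
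\[
(q,p,w)\mapsto(e^{-\tau}q,\,e^{-\tau}p,\,e^{-2\tau}w)
\]
outside a neighborhood of $x$, and let $\chi_\tau$ be the resulting flow. The orbit of $x$ is unchanged, and $D_x(\psi\chi_\tau)^L=D_x\psi^L\circ D_x\chi_\tau$.

Both factors preserve $\xi_x$. The second acts as the scalar $e^{-\tau}$ on $\xi_x$ and as $e^{-2\tau}$ on $T_xM/\xi_x$. So each eigenvalue of $D_x\psi^L$ gets multiplied by $e^{-\tau}$ or $e^{-2\tau}$. An eigenvalue of modulus one therefore occurs for only finitely many $\tau$.
\Qed

\pf{Theorem~\ref{thm-nowhere}}
Let $\phi$ be slow, and let $P\in\cG$ be a positive path ending at $\phi$. Apply Theorem~\ref{thm-closing} to the positive path $s\mapsto\phi R_s$, and then apply Lemma~\ref{lem-hyp}. Choosing first $s$ and then $\tau$ small, we get maps $\phi R_s\chi_\tau$, arbitrarily close to $\phi$, with a hyperbolic periodic point. Such a map is the endpoint of the path
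\begin{equation}\label{eq-perturbed}
t\mapsto P(t)\,R_{s\beta(t)}\,\chi_{\tau\beta(t)} .
\end{equation}
The Hamiltonian of this path is $C^\infty$-close to $h^P$, hence positive.

Hyperbolic periodic points persist under $C^1$-small perturbations. By Lemma~\ref{lem-growth}(ii), each of these maps therefore has a neighborhood free of slow maps. So the slow maps are nowhere dense. The last assertion follows because the sphere is good and $\Cont_+(S^{2n-1})=\Cont_0(S^{2n-1})$.
\Qed

\subsection{Homogeneous Hamiltonians}

In cases (A) and (B) the phase space is the symplectization $M\times(0,\infty)$ of $M=S^{2n-1}$ and $M=S^*Q$, respectively, and $H=rh$. The time-one map $\Phi$ of $H$ is the lift \eqref{eq-lift} of the time-one map $\phi$ of $h$. In both cases $M$ is good and $\phi\in\Cont_+(M)$.

\begin{lemma}\label{lem-stable}
If $H$ is stable, then $\phi$ is conservative.
\end{lemma}

\pf{Lemma~\ref{lem-stable}}
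Let $U:=\bigcup_{k\geq0}\Phi^k(\{r<1\})$, and let $K$ be its closure in the symplectization. By \eqref{eq-stable}, $K\subset\{r\leq C\}$, so $K$ has finite volume. The closed set $\Phi(K)\subset K$ has the same volume. Hence the open set $U\setminus\Phi(K)$ is null, and so empty. It follows that $\Phi(K)=K$.

Thus $\Phi^k(\{r<1\})\subset\{r\leq C\}$ for all $k\in\Z$. By \eqref{eq-lift} this means $1/\kappa_{\phi^k}\leq C$ for all $k\in\Z$, and therefore $\Gamma_k(\phi)\leq C$.
\Qed

\pf{Theorem~\ref{thm-ham}}
Let $H$ be stable, so that $\phi$ is slow by Lemma~\ref{lem-stable}. Construct the maps $\phi R_s\chi_\tau$ as in the proof of Theorem~\ref{thm-nowhere}. Form the path \eqref{eq-perturbed}, now with $P$ equal to the flow of $h$. Its Hamiltonian is $C^\infty$-close to $h$. It coincides with $h$ near $t=0$ and $t=1$, so it is smooth and $1$-periodic.

We obtain Hamiltonians of the same class as $H$, arbitrarily close to $H$, whose time-one contactomorphisms have a hyperbolic periodic point. This is an open condition. By Lemmas~\ref{lem-growth}(ii) and \ref{lem-stable}, it excludes stability.
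\Qed

\pf{Theorem~\ref{thm-light}}
For each $C$, the families of metrics satisfying \eqref{eq-stable} form a closed set. It therefore suffices to approximate every stable family by unstable ones.

Let $H=|p|_{g_t}=rh$ be stable. The Hamiltonian $e^sH$ corresponds to the metrics $e^{-2s}g_t$. Let $\phi_{s,t}$ be the contact flow of $e^sh$. By variation of constants, the Hamiltonian of the path $s\mapsto\phi_{s,1}$ is
\[
\int_0^1\big(\phi_{s,1}\phi_{s,t}^{-1}\big)_*(e^sh_t)\,dt>0 .
\]
By Lemma~\ref{lem-stable} and Theorem~\ref{thm-closing}, after an arbitrarily small rescaling of the metrics the time-one contactomorphism has a periodic point. Keep the name $H$ for the rescaled Hamiltonian, and let $L$ be the minimal period. We have a solution $(q(t),p(t))$ with
\[
q(t+L)=q(t),\qquad p(t+L)=\lambda p(t),\qquad\lambda>0 .
\]
If $\lambda\neq1$, then $H$ is unstable by Lemmas~\ref{lem-growth}(ii) and \ref{lem-stable}. Assume that $\lambda=1$.

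Suppose that $q(t+j)=q(t)$ for some $t$ and some integer $0<j<L$. Then the velocities at these two times differ. Otherwise the momenta would be positively proportional, contradicting the minimality of $L$. So such times $t$ are isolated. We can therefore choose a closed interval $I\subset(0,1)$ and a coordinate chart in $Q$ which contains $q(I)$ and misses $q(I+j)$ for $0<j<L$.

Let $\zeta$ be a function supported in the chart and equal to $1$ near $q(I)$. Let $a(t)$ be a smooth function supported in $I$ with integral $1$. Put
\[
u(t,q):=a(t)\,\zeta(q)\,\frac{\langle p(t),\,q-q(t)\rangle}{H(t,q(t),p(t))},\qquad t\in[0,1],
\]
and extend $u$ periodically in $t$. The Hamiltonian $e^{\delta u}H$ corresponds to the metrics $e^{-2\delta u}g_t$.

The function $u$ vanishes along the curve $(t,q(t))$, $t\in[0,L]$. Along this curve we have $H\,d_qu=a(t)p(t)$ for $t\in I$, and $d_qu=0$ at all other times. Hamilton's equations now show that
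\[
\Big(q(t),\ e^{-\delta\int_0^{\min(t,1)}a}\,p(t)\Big),\qquad t\in[0,L],
\]
is a solution for $e^{\delta u}H$. So the periodic point survives, now with $\lambda=e^{-\delta}$. The perturbed family is thus unstable for every $\delta\neq0$.
\Qed

\section{The case of $S^3$}\label{sec-S3}

Write $z=q+ip\in\C^2$ with $q,p\in\R^2$, and give $S^3$ the form $\alpha=\frac12(q\,dp-p\,dq)$. Hamilton's equations read $\dot q=-H_p$, $\dot p=H_q$, and $R_sz=e^{2is}z$. Put $r=|z|^2$ and
\[
x=\frac{|q|^2-|p|^2}{r},\qquad y=\frac{2\langle q,p\rangle}{r},\qquad w=\frac{2(q_1p_2-q_2p_1)}{r}.
\]
Then $x^2+y^2+w^2=1$. The map $(x,y,w):S^3\to S^2$ is the quotient by the real rotations $T_\theta\in SO(2)\subset U(2)$. The Reeb flow induces rotations of $S^2$ about the $w$-axis.

For a Hamiltonian $H=\frac14r\,g(y,w)$, both $rg$ and $rw$ are conserved, and a direct computation gives
\begin{equation}\label{eq-reduced}
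\begin{aligned}
\dot x&=-y(g-wg_w)-w^2g_y, &\qquad \dot y&=x(g-wg_w),\\
\dot w&=xwg_y, & \dot r&=-rxg_y .
\end{aligned}
\end{equation}

\pf{Proposition~\ref{prop-sharp}}
Choose an integer $l\geq1$ with $1/(2l)\leq\delta$, and take
\[
g:=y\,(y^{2l}+\eta w^{2l}),\qquad\eta:=(2l)^{-l-1}.
\]
Away from the poles $(\pm1,0,0)$ we have $g_y=(2l+1)y^{2l}+\eta w^{2l}>0$, and also
\[
-\dot x=y^{2l+2}-(2l-1)\eta y^2w^{2l}+(2l+1)y^{2l}w^2+\eta w^{2l+2}>0 .
\]
Indeed, the negative term is absorbed by the last term if $(2l-1)y^2\leq w^2$, and by the first term otherwise.

Let $\psi$ be the time-$\tau$ map of the corresponding contact flow. We take $\tau>0$ so small that $x$ changes by at most $1/4$ in time $\tau$. Put
\[
\phi:=T_\theta\psi,\qquad\theta/\pi\ \text{irrational}.
\]
Since $T_\theta$ preserves $\alpha$ and commutes with $\psi$, we have $\Gamma_k(\phi)=\Gamma_k(\psi)$.

\medskip\noindent
{\sc Growth.} Put $\nu:=(y^2+w^2)^{1/2}\leq1$. Along solutions with $\nu=0$ the function $r$ is constant. Along the others, \eqref{eq-reduced} gives $|\dot\nu|\leq C\nu^{2l+1}$. So $\nu^{-2l}$ has bounded derivative, and
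\[
\nu(0)/\nu(t)\leq C(1+|t|)^{1/(2l)}\quad\text{for all }t\in\R .
\]
If $|w(t)|\geq|y(t)|$, conservation of $rw$ gives $r(t)/r(0)\leq\sqrt2\,\nu(0)/\nu(t)$. Otherwise $|g|\geq(\nu/\sqrt2)^{2l+1}$ at time $t$, and conservation of $rg$ gives $r(t)/r(0)\leq C(\nu(0)/\nu(t))^{2l+1}$. In all cases
\[
r(t)/r(0)\leq C(1+|t|)^{1+1/(2l)} .
\]
This holds for both signs of $t$, so $\Gamma_k(\phi)=O(k^{1+\delta})$ by \eqref{eq-lift}.

\medskip\noindent
{\sc Absence of periodic points.} Let $f_s:S^2\to S^2$ be the map induced by $R_s\phi$. We have $x\circ f_0\leq x$, with strict inequality away from the poles. So for small $|s|$,
\[
x\circ f_s<x\ \text{ on }\{|x|\leq7/8\},\qquad x\circ f_s\leq x+1/16\ \text{ everywhere}.
\]
Hence $f_s$ maps $\{x\leq c\}$ into $\{x<c\}$ for every $c\in[-3/4,3/4]$. Each periodic orbit of $f_s$ therefore lies in one of the two caps $\{\pm x>3/4\}$.

A flow segment of duration $\tau$ starting in a cap keeps the sign of $x$. By \eqref{eq-reduced}, at points with $w\neq0$ the map $f_s$ strictly increases $|w|$ in one cap and strictly decreases it in the other. So all periodic points of $R_s\phi$ lie in $\{w=0\}$.

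The set $\{w=0\}$ is the union of the circles $S^3\cap\C v$, where $v\in\R^2$ is a unit vector. The line $\C v$ is the fixed set of a reflection in $O(2)\subset U(2)$. This reflection preserves $r$ and $y$ and reverses $w$, so it preserves $H$. Consequently $\psi$, like $R_s$, maps each of these circles to itself.

It follows that $(R_s\phi)^k$ maps $S^3\cap\C v$ to $S^3\cap\C\,T_{k\theta}v$. For $k\geq1$ these two circles are disjoint, because $\theta/\pi$ is irrational. So $R_s\phi$ has no periodic points.
\Qed

\end{document}
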